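\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ke}{\mathsf{e}}
\newcommand{\bo}{\mathsf{b}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\res}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\err}{\mathrm{err}}
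\newcommand{\tO}{\widetilde{O}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\mal}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\renewcommand{\bar}{\overline}

\title{A Lee--Huang--Yang formula for the lower tail of the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider the KPZ equation on a three-dimensional torus of side $L$, driven by spatially smooth noise of any fixed strength in the $L^2$ phase. The event $h(t,0)\le-\zeta t$ has probability $\exp(-tL^3\Phi_L(\zeta)+o(t))$. We prove that, as $L\to\infty$ and then $\zeta\to0$,
\[
\Phi_L(\zeta)=\frac{\zeta^2}{2g}+\frac{8}{15\pi^2}\,\zeta^{5/2}+o(\zeta^{5/2}),
\]
provided that the critical moment $p_*$ of the partition function exceeds $\frac52$. Here $g$ is the effective variance. The second term is independent of the noise, and its coefficient is the Lee--Huang--Yang constant of the dilute Bose gas. When $p_*<\frac52$ the formula fails, and the second term has exponent $p_*$. For $p_*>\frac52$ we also show that the slowed surface has Gaussian fluctuations with Bogoliubov's dispersion relation. The proof uses convex duality for a stochastic control problem and requires no exact solvability.
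\end{abstract}

\maketitle

\section{Introduction}
This article concerns the probability of abnormally slow growth in the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ} in \emph{three} space dimensions:
\begin{equation}\label{eq:kpz}
\d h=\big(\tfrac12\Delta h+\tfrac12|\nabla h|^2-\tfrac12R(0)\big)\d t+\d W,\qquad h(0,\cdot)=0 .
\end{equation}
The noise is $W=\varphi*B$, where $B$ is a cylindrical Wiener process and $\varphi=\beta\varphi_0$, with $\beta>0$ and $\varphi_0\geq0$ smooth, radial, nonzero and supported in the unit ball. Its spatial covariance is $R=\varphi*\varphi$. The \textbf{partition function} $U=e^h$ solves the Stochastic Heat Equation (SHE)
\begin{equation}\label{eq:she}
\d U=\tfrac12\Delta U\,\d t+U\,\d W,\qquad U(0,\cdot)=1 .
\end{equation}

Slowing the growth of a surface requires the noise to cooperate over a whole region of spacetime. In one dimension the cost of this is known exactly. For white noise and narrow wedge data, Tsai \cite{Tsai} proved the lower tail large deviation principle at speed $t^2$, with the rate function predicted in \cite{SMP}; see also \cite{CG,CC}. On a ring, the Bethe ansatz gives the large deviation functions of \cite{DL,BD}. All of these results start from integrability.

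No such structure is available in higher dimensions. For lattice models, the order of magnitude of lower deviation probabilities is studied in \cite{BA,CGM}. Sub-Gaussian bounds on the lower tail in weak disorder are proved in \cite{CH,CCM}. In the physics literature, weak noise limits are analyzed in \cite{MSV} for $d>2$ and in \cite{LD} for $d=2$. We are not aware of an earlier result that identifies the cost per unit volume of slow growth in a dimension $d>1$, at a fixed noise strength. Here we obtain its first two terms in $d=3$.

We need three quantities attached to \eqref{eq:she} on $\R^3$. The first two are
\[
\beta_2:=\sup\Big\{\beta:\sup_t\Ex[U(t,0)^2]<\infty\Big\}>0,\qquad
p_*:=\sup\Big\{p:\sup_t\Ex[U(t,0)^p]<\infty\Big\}.
\]
We assume throughout that $\beta<\beta_2$, which is the \textbf{$L^2$ phase}. Hypercontractivity gives $p_*\ge1+(\beta_2/\beta)^2>2$. For a standard Brownian motion $\gamma$, set
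\begin{equation}\label{eq:g}
1+\omega(x):=\Ex\exp\Big(\int_0^\infty R(x+\sqrt2\gamma_s)\,\d s\Big),\qquad g:=\int_{\R^3}R\,(1+\omega).
\end{equation}
Then $\Ex[U(t,0)U(t,x)]\uparrow1+\omega(x)$. The function $\omega$ is bounded, solves $\Delta\omega+R(1+\omega)=0$, and equals $g/(4\pi|x|)$ for $|x|\ge2$. The third quantity, $g$, is the \textbf{effective variance} in the Edwards--Wilkinson limit of \eqref{eq:kpz}; see \cite{MU,DGRZ,CNN}.

Now pose \eqref{eq:kpz} on $\T_L:=(\R/L\Z)^3$. We show in Section~\ref{sect:final} that the rate function
\begin{equation}\label{eq:Phi}
\Phi_L(\zeta):=-\lim_{t\to\infty}\frac1{tL^3}\log\Pr\big[h(t,0)\le-\zeta t\big]
\end{equation}
exists. Let $\Phi$ denote either $\liminf_{L\to\infty}\Phi_L$ or $\limsup_{L\to\infty}\Phi_L$. Our statements hold for both.

\begin{theorem}\label{thm:main}
Fix $\beta<\beta_2$.
\begin{enumerate}
\item[(a)] If $p_*>\frac52$, and in particular if $\beta<\sqrt{2/3}\,\beta_2$, then as $\zeta\downarrow0$,
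\begin{equation}\label{eq:LHY}
\Phi(\zeta)=\frac{\zeta^2}{2g}+\frac8{15\pi^2}\,\zeta^{5/2}+o(\zeta^{5/2}).
\end{equation}
\item[(b)] If $p_*\le\frac52$, then \eqref{eq:LHY} holds with $\ge$ in place of $=$, and
\[
\sup\Big\{s:\ \Phi(\zeta)-\frac{\zeta^2}{2g}=O(\zeta^s)\text{ as }\zeta\downarrow0\Big\}=p_* .
\]
In particular \eqref{eq:LHY} is false whenever $p_*<\frac52$.
\end{enumerate}
\end{theorem}

The first term in \eqref{eq:LHY} is what the Edwards--Wilkinson equation would give. The second is caused by the nonlinearity, although the nonlinearity is irrelevant for typical fluctuations in this phase. It depends on neither $\beta$ nor $\varphi_0$.

We derive Theorem~\ref{thm:main} from a statement on negative moments whose order is proportional to the volume. Set
\begin{equation}\label{eq:Lambda}
\Lambda_L(\rho):=\lim_{t\to\infty}\frac1{tL^3}\log\Ex\big[U(t,0)^{-\rho L^3}\big],\qquad
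\Lambda^-:=\liminf_{L\to\infty}\Lambda_L,\qquad\Lambda^+:=\limsup_{L\to\infty}\Lambda_L,
\end{equation}
and write $c_0:=8/(15\pi^2)$.

\begin{theorem}\label{thm:moment}
Fix $\beta<\beta_2$. The following hold as $\rho\downarrow0$.
\begin{enumerate}
\item[(a)] If $p_*>\frac52$, then $\Lambda^-(\rho)\ge\frac12g\rho^2-(c_0+o(1))(g\rho)^{5/2}$. If $p_*\le\frac52$, then $\Lambda^-(\rho)\ge\frac12g\rho^2-O(\rho^s)$ for every $s<p_*$.
\item[(b)] $\Lambda^+(\rho)\le\frac12g\rho^2-(c_0-o(1))(g\rho)^{5/2}$.
\item[(c)] If $\Lambda^+(\rho)\ge\frac12g\rho^2-O(\rho^s)$, then $p_*\ge s$.
\end{enumerate}
\end{theorem}

The proof also describes the slowed surface. Let $\Pr^*$ be the \textbf{tilted law}
\begin{equation}\label{eq:tilt}
\d\Pr^*\propto\exp\Big(-\rho\int_{\T_L}h(T,x)\,\d x\Big)\d\Pr .
\end{equation}
In Fourier integrals, $\d k$ always includes the factor $(2\pi)^{-3}$.

\begin{theorem}\label{thm:field}
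Assume $\beta<\beta_2$ and $p_*>\frac52$. Put $T=\rho^{-3}$ and $\ell=(g\rho)^{-1/2}$, and let $t_0$ be an independent uniform time in $[0,T/2]$. Fix finitely many $\tau_i\ge0$ and $f_i\in C_c^\infty(\R^3)$ with $\int f_i=0$. Under $\Pr^*$, as $L\to\infty$ and then $\rho\to0$, the variables
$\ell^{1/2}\int f_i(x)\,h(t_0+\ell^2\tau_i,\ell x)\,\d x$
converge jointly in law to a centered Gaussian vector with covariance
\begin{equation}\label{eq:cov}
g\int\hat f_i(k)\,\bar{\hat f_j(k)}\;\frac{e^{-|\tau_i-\tau_j|\bo_1(k)}}{2\bo_1(k)}\,\d k,\qquad
\bo_1(k):=\sqrt{|k|^2+\tfrac14|k|^4}.
\end{equation}
\end{theorem}

For large $|k|$ this is the Edwards--Wilkinson covariance, with dynamic exponent $2$. For small $|k|$ it is the covariance of the four-dimensional Gaussian free field, with dynamic exponent $1$.

\subsection{A heuristic of the proof}
This subsection is not rigorous, and nothing below depends on it. For a positive integer $N$, the growth rate of $\Ex[U^N]$ is minus the ground state energy of $N$ bosons with pair potential $-R$. This is the replica method \cite{Kardar}; see \cite{NN} for its use in $d=3$. The potential $-R$ has scattering length $-g/(4\pi)$. For a repulsive gas with scattering length $\mathsf g/(4\pi)$ and small density $\mathsf n$, Bogoliubov's theory \cite{Bog} leads to the Lee--Huang--Yang formula \cite{LHY} for the energy per unit volume,
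\[
\tfrac12\mathsf g\mathsf n^2+c_0(\mathsf g\mathsf n)^{5/2}+\cdots .
\]
It was proved in \cite{YY,FS1,FS2,BBCOS}. Our gas is attractive, so the formula makes no sense at positive density. But if we put $\mathsf g=-g$ and $\mathsf n=-\rho$, then $\mathsf g\mathsf n>0$, and we obtain the expansion in Theorem~\ref{thm:moment}. Such continuations in the number of replicas are used in one dimension in \cite{BD,EK}.

There is no Hamiltonian with a negative number of particles, and the continuation can give the wrong answer. To see why, note that a slowed surface receives a negative drift of about $\rho R*U$. Its Cameron--Martin cost is $\frac12\rho^2\Ex[U\,R*U]\approx\frac12g\rho^2$. At a peak where $U\gg1/\rho$, this drift is more than enough to remove the peak. Reducing it there saves about $\rho^2\Ex[U^2;U>1/\rho]\approx\rho^{p_*}$, which exceeds $\rho^{5/2}$ when $p_*<\frac52$.

\subsection{Overview of the proof}
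As in \cite{Tsai}, the lower bound comes from adding a drift to the noise, and the upper bound from a convexity argument showing that no drift does better. In \cite{Tsai} a deterministic drift suffices. Here the drift must respond to the noise, both on scale $1$, which produces $g$, and on scale $\ell$, which produces $c_0$.

We compare the drifted surface with $\log Z$, where $Z$ solves a \emph{linear} SHE whose generator has Bogoliubov's dispersion as its symbol. This symbol is a L\'evy exponent, so $Z$ is positive and inherits the moment bounds of $U$. The difference of the two surfaces solves an equation without noise. We test it against a trial density $n=ZY$, where $Y$ varies slowly. If $n$ solves the adjoint equation up to a small divergence, we obtain an upper bound that holds for every drift (Proposition~\ref{prop:dual}).

For the lower bound we use the drift $\varphi*n$. We multiply $n$ by an exponential factor that damps high peaks, in the manner of a Jastrow factor \cite{Jastrow}. The error due to this factor, estimated in \eqref{eq:screen}, is the only place where $p_*>\frac52$ is needed.

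The representation of exponential moments by drifts is due to F\"ollmer and to Bou\'e and Dupuis \cite{Follmer,BoueDupuis}; it was applied to field theory in \cite{BG}. Convex duality for stochastic control goes back to \cite{Bismut}.

\subsection{Scope of the results}
We do not prove that $\Phi_L(\zeta)$ converges as $L\to\infty$ for fixed $\zeta$, and we do not decide whether \eqref{eq:LHY} holds when $p_*=\frac52$. For lattice polymers $p_*$ is left-continuous in $\beta$ \cite{JL}, so that $p_*<\frac52$ on an interval below $\beta_2$. We expect the same for \eqref{eq:she}, but neither prove nor use it.

\subsection*{Outline}
Section~\ref{sect:tools} sets up the duality and the field $Z$. Section~\ref{sect:proof} proves Theorem~\ref{thm:moment}, and Section~\ref{sect:final} deduces Theorems~\ref{thm:main} and~\ref{thm:field}.

\section{Basic tools}\label{sect:tools}
Fix $p\in(2,p_*\wedge\frac83)$, with $p>\frac52$ if $p_*>\frac52$. The letter $q$ denotes an exponent in $(2,p]$ that may decrease from line to line, and $m$ denotes an arbitrary finite exponent. The norm $\norm{\cdot}_m$ is that of $L^m(\Pr)$. For a field $F$ on $\T_L$ we write $\bar F$ for its spatial average and $\av F:=\Ex\bar F$. \emph{Stationary} refers to translations in space. Kernels on $\R^3$ act on $\T_L$ by periodization, and $\Delta^{-1}F$ means $\Delta^{-1}(F-\bar F)$.

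Given $\rho,\eta\in(0,1)$ and $M\ge1$, set
\[
\delta:=g\rho,\qquad\ell:=\delta^{-1/2},\qquad\e:=\ell^{-1/2},\qquad r:=\eta\ell,\qquad A:=\log(1/\rho).
\]
Note that $\delta\ell=\e^2$ and $g\rho\delta\e^2=\delta^{5/2}$. Except in Section~\ref{sect:nec}, the time horizon $T$ will be $M\ell^2$ or $\rho^{-3}$. Limits are taken in the order
\[
L\to\infty,\qquad\rho\to0,\qquad\eta\to0,\qquad M\to\infty .
\]
Accordingly, estimates are asserted for $\rho$ small given $(\eta,M)$, and for $L$ large given all other parameters. They are uniform in $t\le T$. Constants $c,C$ depend only on $\varphi$ and the exponents, and $C_M$ may also depend on $M$. We write $X=\tO(Y)$ if $|X|\le C(\eta,M)A^CY$, and $X=o(Y)$ if $X/Y$ vanishes after the first three limits. For instance, $\tO(\e^3)$ and $C\eta\e^2$ are both $o(\e^2)$. Terms that vanish after the first limit are written $o_L(1)$. Since $L\to\infty$ comes first, we write Fourier sums as integrals.

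\subsection{Moments and finite times}
Let $\hk_t$ be the kernel of $e^{t\Delta/2}$ on $\R^3$. Let $\cG(t,x;s,x')$ be the fundamental solution of \eqref{eq:she} on $\R^3$ with the periodically extended noise, and let $D_{s,u}$ be the Malliavin derivative with respect to $B$.

By the Feynman--Kac formula, $U(t,x)$ is a mixture of exponentials of linear functionals of $B$. Its conditional expectation $U_{[k]}$ given $k$ Gaussian coordinates is thus a log-convex function on $\R^k$. For initial data $e^f$, it is jointly log-convex in $f$ and these coordinates. We apply convexity arguments to $U_{[k]}$ and let $k\to\infty$. This is legitimate because $U^{\pm1}$ have all moments at each fixed time.

\begin{lemma}\label{lem:mom}
For every $T$, all large $L$, and $s<t\le T$,
\[
\norm{U(t,x)}_p\le C,\qquad\norm{1/U(t,x)}_m\le C,\qquad\norm{\cG(t,x;s,x')}_q\le C\hk_{t-s}(x-x').
\]
\end{lemma}
\begin{proof}
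On a bounded time interval, the Feynman--Kac formula shows that the moments of $U^{\pm1}$ and $\cG/\hk$ converge, as $L\to\infty$, to those on $\R^3$. For $\cG/\hk$ they do not depend on $x,x'$. So we may work on $\R^3$, where the first bound holds by the definition of $p_*$.

The second follows by Talagrand's argument, as in \cite{CH,CCM}. With $X=\int_0^tR(\sqrt2\gamma_s)\d s$, we have $\Ex\norm{DU}_{L^2}^2=\Ex[Xe^X]\le C$, because $\beta<\beta_2$. By the Paley--Zygmund and Markov inequalities, the set $\{U_{[k]}\ge\frac12,\ |\nabla U_{[k]}|\le C\}\subset\R^k$ has probability at least $c$. At distance $d$ from this set, convexity gives $\log U_{[k]}\ge-\log2-2Cd$. Gaussian concentration gives the claim.

For the third, $\Ex[(\cG/\hk)^2]=e^{(t-s)(\Delta+R)}(0,0)/e^{(t-s)\Delta}(0,0)$. Conjugation by $1+\omega\in[1,C]$ turns $\Delta+R$ into $(1+\omega)^{-2}\dv((1+\omega)^2\nabla)$, so the ratio is bounded by Nash's inequality. Apply this at some $\beta'\in(\beta,\beta_2)$, and use hypercontractivity with $q\le1+(\beta'/\beta)^2$.
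\end{proof}

Put $N:=\rho L^3$ and
\[
G^+(T):=L^{-3}\log\Ex\big[e^{-N\bar h(T)}\big],\qquad G^-(T):=L^{-3}\log\Ex\big[\bar U(T)^{-N}\big].
\]

\begin{lemma}\label{lem:finite}
The limit $\Lambda_L(\rho)$ exists, and $G^-(T)\le T\Lambda_L(\rho)\le G^+(T)$ for every $T>0$.
\end{lemma}
\begin{proof}
As a function of the initial height, $\Ex e^{-N\bar h(T)}$ is translation invariant, and it is log-concave by Pr\'ekopa's theorem. It therefore increases when the initial height is replaced by its average. By the Markov property, $G^+$ is subadditive. As a function of $U(0,\cdot)$, the quantity $\Ex\bar U(T)^{-N}$ is translation invariant and convex. In the same way, $G^-$ is superadditive. Finally, Jensen's inequality gives
\[
G^-(T)\le G^+(T)\le L^{-3}\log\Ex[U(T,0)^{-N}]\le G^-(T-1)+C(L,\rho).
\]
For the last step, write $U(T,0)$ as the integral of the periodized $\cG(T,0;T-1,\cdot)$ against $U(T-1,\cdot)$. Fekete's lemma concludes the proof.
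\end{proof}

\subsection{Duality}
Let $F,F'$ be stationary fields that are semimartingales in $t$ and smooth in $x$. With $F^{\rm dr}$ the drift of $F$, define
\[
\cA F:=F^{\rm dr}+\tfrac12\Delta F+\frac{\d[F(x),W(x)]}{\d t},\qquad
\Gamma(F,F'):=\nabla F\cdot\nabla F'+\frac{\d[F(x),F'(x)]}{\d t},
\]
and $\Gamma(F):=\Gamma(F,F)$. It\^o's formula gives
\[
\cA(FF')=F\cA F'+F'\cA F+\Gamma(F,F'),\qquad\cA\psi(F)=\psi'(F)\cA F+\tfrac12\psi''(F)\Gamma(F).
\]
If a stationary field $X$ solves $\d X=(\frac12\Delta X+H)\d t+X\d W$, then
\begin{equation}\label{eq:ito}
\tfrac{\d}{\d t}\Ex[XF]=\Ex[X\cA F+HF].
\end{equation}

A \textbf{trial triple} consists of adapted stationary fields $Z>0$, $S$ and $Y>0$ with
\[
\d Z=(\tfrac12\Delta Z-S)\d t+Z\d W,\qquad Z(0)=1 .
\]
Its density, residual and energy are
\begin{equation}\label{eq:triple}
n:=ZY,\qquad\res:=Z\cA Y-YS,\qquad\cL(t):=\tfrac12\Ex[n\,R*n]-\Ex[YS].
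\end{equation}
We require that $\Ex n=\rho$, so that $\Ex\res=0$ by \eqref{eq:ito}. We also require that
\[
\norm{\bar\res}_2+\norm{\bar n-\rho}_2=o_L(1),\qquad\norm n_2+\Ex|YS|\le C\rho,\qquad\norm{\log Z}_2\le C .
\]
Let $j,j'$ be stationary vector fields with $\dv j=\res-\bar\res$ and $\dv j'=n-\bar n$. We use only two triples: $(U,0,\rho)$, and the one built in Section~\ref{sect:trial}. In both, all fields have all moments for fixed $L,T$, so the stochastic integrals below have mean zero.

For an adapted drift $v$, let $h^v$ solve \eqref{eq:kpz} with $B$ replaced by $B-\int v\,\d t$. In $w:=h^v-\log Z$ the noise cancels:
\begin{equation}\label{eq:w}
\partial_tw=\tfrac12\Delta w+\nabla\log Z\cdot\nabla w+\tfrac12|\nabla w|^2-\varphi*v+S/Z .
\end{equation}
Since $n^{\rm dr}+\frac12\Delta n-\dv(Y\nabla Z)=\res$, integration by parts gives
\begin{equation}\label{eq:key}
\tfrac{\d}{\d t}\av{nw}=\big\langle\tfrac12n|\nabla w|^2-j\cdot\nabla w-n\,\varphi*v+YS\big\rangle+\Ex[\bar\res\,\bar w].
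\end{equation}

We recall two consequences of Girsanov's theorem \cite{Follmer,Lehec}. First, for adapted $v$, the law of $B-\int v\,\d t$ has relative entropy at most $\frac12\Ex\int\norm v_{L^2}^2\d t$ with respect to that of $B$. Second, for a law $\Pr^*\sim\Pr$ of finite relative entropy, there is a unique adapted $v$, the \textbf{F\"ollmer drift}, such that $B^*=B+\int v\,\d t$ is a cylindrical Wiener process under $\Pr^*$. The relative entropy then equals $\frac12\Ex^*\int\norm v_{L^2}^2\d t$.

\begin{proposition}\label{prop:dual}
Let $T\geq1$, and let $v$ be the F\"ollmer drift of \eqref{eq:tilt}. Under $\Pr^*$, construct a trial triple from $B^*$, put $w=h-\log Z$, and set
\[
\cD:=\int_0^{T-1}\big\langle\tfrac12(v-\varphi*n)^2+\tfrac14n|\nabla w|^2\big\rangle\,\d t\ \ge0 .
\]
Then
\[
G^+(T)+\cD\le\int_0^{T-1}\cL\,\d t+2\int_0^T\Ex\frac{|j|^2}n\,\d t+8\sup_{t\le T}\Ex\frac{|j'|^2}n+C\rho+o_L(1).
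\]
\end{proposition}
\begin{proof}
Expectations are under $\Pr^*$, and $W^*=\varphi*B^*$. The entropy identity reads
\begin{equation}\label{eq:entropy}
G^+(T)=-\rho\av{h(T)}-\tfrac12\int_0^T\av{v^2}\,\d t .
\end{equation}
Averaging \eqref{eq:kpz} in space gives, for $t\le t'$,
\begin{equation}\label{eq:mean}
\bar h(t')-\bar h(t)\ge-\int_t^{t'}\big(\tfrac12R(0)+\bar{\varphi*v}\big)\d s+\bar{W^*}(t')-\bar{W^*}(t).
\end{equation}

We first dispose of the spatial averages. By Jensen's inequality $G^+\ge0$. Together with \eqref{eq:entropy} and \eqref{eq:mean}, this bounds $\int_0^T\av{v^2}$ uniformly in $L$. It also gives $\Pr^*[\bar h(T)>u]\le e^{-Nu}$. Using \eqref{eq:mean} on $[0,t]$ and on $[t,T]$, we find that $\sup_t\norm{\bar w(t)}_2$ is bounded uniformly in $L$. Hence $\Ex[\bar\res\,\bar w]$ and $\Ex[(\bar n-\rho)\bar w]$ are $o_L(1)$.

Let $\alpha(t)=1\wedge(T-t)^2$. Then $|\alpha'|$ is a probability density on $[T-1,T]$, and $|\alpha'|\le2\sqrt\alpha$. By \eqref{eq:mean},
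\[
\av{h(T)}\ge\int_0^T|\alpha'|\av h\,\d t-\int_0^T(1-\alpha)\av{\varphi*v}\,\d t-C .
\]
Moreover $\rho\av h\ge\av{nw}+\av{j'\cdot\nabla w}-C\rho-o_L(1)$, and $\int|\alpha'|\av{nw}=\int\alpha\frac{\d}{\d t}\av{nw}$. Insert these relations and \eqref{eq:key} into \eqref{eq:entropy}. With $n_\alpha:=\alpha n+(1-\alpha)\rho$, we obtain
\[
G^+(T)\le\int_0^T\Big\langle v\,\varphi*n_\alpha-\tfrac12v^2-\alpha YS-\tfrac\alpha2n|\nabla w|^2+(\alpha j-|\alpha'|j')\cdot\nabla w\Big\rangle\d t+C\rho+o_L(1).
\]
The first two terms give $\frac12\av{n_\alpha R*n_\alpha}-\frac12\av{(v-\varphi*n_\alpha)^2}$. The last term is at most
\[
\tfrac\alpha4n|\nabla w|^2+2|j|^2/n+8\cdot\mathbf1_{\{t>T-1\}}|j'|^2/n .
\]
On $[T-1,T]$, the terms $\frac12\av{n_\alpha R*n_\alpha}-\alpha\av{YS}$ contribute at most $C\rho$.
\end{proof}

\subsection{The reference field}
Define
\[
\ke(k):=\tfrac12|k|^2,\qquad\bo(k):=\sqrt{\ke^2+2\delta\ke},\qquad\hat\kappa:=(\ke+\delta-\bo)/\delta .
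\]
In terms of $u=\delta/(\ke+\delta)$ we have $\hat\kappa=(1-\sqrt{1-u^2})/u$. This is a power series in $u$ with nonnegative coefficients of total mass one. Since $u$ is the Fourier transform of a probability density, so is $\hat\kappa$. Direct computation gives
\begin{gather}
\bo-\ke=\delta(1-\hat\kappa)=(\bo+\ke)\hat\kappa,\qquad\delta(1-\hat\kappa^2)=2\bo\hat\kappa,\label{eq:ric}\\
0\le\hat\kappa\le\frac\delta{\ke+\delta},\qquad1-\hat\kappa\le\ell|k|,\qquad\bo\ge\ke\vee\frac{|k|}\ell.\label{eq:symb}
\end{gather}
From now on, except in Section~\ref{sect:nec}, $Z$ is the solution of
\begin{equation}\label{eq:Z}
\d Z=(\tfrac12\Delta Z-S)\d t+Z\d W,\qquad S:=\delta(Z-\kappa*Z),\qquad Z(0)=1,
\end{equation}
and $z:=Z-1$. Let $P_t$ be the probability density with $\hat P_t=e^{-t\bo}$, so that $z(t)=\int_0^tP_{t-s}*(Z\,\d W)$.

The field $Z$ is an average over compound Poisson paths with rate $\delta$ and jump law $\kappa$. For a given path, one solves \eqref{eq:she} and translates the solution at each jump. A time-dependent translation does not change the law of the noise. So Jensen's inequality and Lemma~\ref{lem:mom} give, for $Z$ and its fundamental solution $\cG^Z$,
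\begin{equation}\label{eq:Zmom}
\norm Z_p\le\norm U_p\le C,\qquad\norm{1/Z}_m\le C,\qquad\norm{\cG^Z(t,x;s,x')}_q\le CP_{t-s}(x-x').
\end{equation}
Keeping only the path without jumps gives $Z\ge e^{-\delta t}U$.

We need a bounded local approximation of $Z$. Let $Z_A(t,x)$ and $U_A(t,x)$ be the solutions of \eqref{eq:Z} and \eqref{eq:she} restarted from $1$ at time $(t-A)_+$. In the Feynman--Kac formula for $U_A(t,x)$, keep only the paths that stay within distance $A$ of $x$. Let $\sigma(t,x)$ be the minimum of the result and $A$. It depends only on the noise in the last $A$ units of time and within distance $A+1$ of $x$. We claim that, as $L\to\infty$ and then $\rho\to0$,
\begin{equation}\label{eq:sigma}
\norm{Z-Z_A}_p+\norm{Z-U_A}_p+\norm{Z-\sigma}_p\to0 .
\end{equation}
Indeed, $\norm{Z_A-U_A}_2\le C\delta A$ by the jump representation. For $t\le A$ we have $Z=Z_A$. For $t>A$, the variable $Z_A$ is a conditional expectation of $Z$, so
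\[
\norm{Z-Z_A}_2^2\le1+\omega(0)-\Ex Z_A^2+o_L(1)\to0 .
\]
Clearly $\norm{U_A-\sigma}_1\to0$. Interpolation with an exponent in $(p,p_*)$ gives \eqref{eq:sigma}. We put
\[
\tilde z(t):=\int_0^tP_{t-s}*(\sigma\,\d W).
\]

\begin{lemma}\label{lem:bdg}
Let $X=\int_0^t\mu*P_{t-s}*(f\,\d W)$, for a kernel $\mu$ and an adapted field $f$. Then
\[
\norm X_p^2\le C\sup\norm f_p^2\int|\hat\mu|^2\,(t\wedge\bo^{-1})\,\d k .
\]
If $f=\sigma$, then also $\norm X_m^2\le C\int|\hat\mu|^2\bo^{-1}\d k+CA^6(\int|\hat\mu|\,\d k)^2$.
\end{lemma}
\begin{proof}
Let $F=\mu*P_{t-s}$, centered at the point of evaluation. By Young's inequality, the quadratic variation of $X$ is at most $C\iint F^2f^2$. The Burkholder--Davis--Gundy and Minkowski inequalities give the first bound.

For the second, cut spacetime into boxes of side comparable to $A$. Sort them into a bounded number of classes, within each of which the restrictions of $\sigma$ are independent. Each box contributes at most $CA^6\sup F^2$ to $\iint F^2\sigma^2$. Rosenthal's inequality for nonnegative variables gives
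\begin{equation}\label{eq:rosen}
\Big\Vert\iint F^2\sigma^2\Big\Vert_m\le C\iint F^2+CA^6\sup F^2 ,
\end{equation}
and the second bound follows. The same argument gives \eqref{eq:rosen} for integrals over space alone.
\end{proof}

The last tool writes a field as a divergence. For a stationary field $F$ at time $t$, let $\mal F_q$ be the infimum of the constants $K$ such that, for some probability measure $\nu$,
\[
\norm{D_{s,u}F(t,x)}_q\le K\,(P_{t-s}*\nu)(x-u)\quad\text{for a.e. }(s,u).
\]
This is a seminorm, and $\mal{\mu*F}_q\le\norm\mu_{L^1}\mal F_q$. It obeys the chain rule, and the Leibniz rule with H\"older exponents. We have
\begin{equation}\label{eq:mal}
\mal Z_q\le C,\qquad\mal\sigma_m+\mal{\tilde z}_m=\tO(1).
\end{equation}
The first bound follows from \eqref{eq:Zmom} and
\begin{equation}\label{eq:DZ}
D_{s,u}Z(t,x)=\int\cG^Z(t,x;s,x')\,Z(s,x')\,\varphi(x'-u)\,\d x',
\end{equation}
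in which the first two factors are independent. For the others, note that $|D_{s,u}\sigma(t,x)|\le CA\,\mathbf1\{t-s\le A,\ |x-u|\le A+1\}$, and that
\[
D_{s,u}\tilde z(t)=P_{t-s}*\big(\sigma(s)\varphi(\cdot-u)\big)+\int_s^{(s+A)\wedge t}P_{t-t'}*\big(D_{s,u}\sigma(t')\,\d W\big).
\]
Now use the Burkholder--Davis--Gundy inequality, $R\le R(0)$, and the bound $\mathbf1_{|\cdot|\le A+1}\le2P_\tau*\mathbf1_{|\cdot|\le2A+2}$ for $\tau\le A$.

\begin{lemma}\label{lem:div}
For a stationary field $F$ at a time $t\le T\le\rho^{-3}$,
\[
\norm{\bar F-\Ex F}_q\le CT^{1/2}L^{-3/2}\mal F_q,\qquad
\norm{\nabla\Delta^{-1}F}_q\le C\ell\norm F_q+CA\,\ell\e\,\mal F_q .
\]
\end{lemma}
\begin{proof}
The Gaussian Poincar\'e inequality in $L^q$ and Minkowski's inequality give $\norm{X-\Ex X}_q^2\le C\iint\norm{D_{s,u}X}_q^2\,\d s\,\d u$. This yields the first bound.

For the second, write $\nabla\Delta^{-1}F=-\frac12\int_0^\infty\nabla\hk_\tau*F\,\d\tau$. The range $\tau\le\ell^2$ contributes at most $C\ell\norm F_q$. For $\ell^2\le\tau\le L^2$, use $|\nabla\hk_\tau|\le C\tau^{-1/2}\hk_{2\tau}$, the Poincar\'e inequality, Plancherel's identity and \eqref{eq:symb}:
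\[
\norm{\nabla\hk_\tau*F}_q^2\le\frac{C\mal F_q^2}{\tau L^3}\sum_ke^{-2\tau|k|^2}\Big(T\wedge\frac\ell{|k|}\Big)
\le\frac{C\mal F_q^2}\tau\min\Big(\frac\ell\tau+\frac T{L^3},\ \frac T{\tau^{3/2}}\Big).
\]
Integrate the square root, using the first entry of the minimum for $\tau\le\rho^{-6}$ and the second afterwards. The result is at most $CA\ell^{1/2}\mal F_q$, and $\ell^{1/2}=\ell\e$. For $\tau\ge L^2$, the periodization of $\nabla\hk_{\tau-L^2/2}$ has $L^1$ norm at most $CL^{-1}e^{-c\tau/L^2}$. Apply it to $\hk_{L^2/2}*F-\Ex F$, whose norm is at most $CT^{1/2}L^{-3/2}\mal F_q$. This range thus contributes $o_L(1)\mal F_q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:moment}}\label{sect:proof}
We first complete $(Z,S)$ to a trial triple and compute its energy. The same triple is then used for both bounds.

\subsection{The trial density}\label{sect:trial}
Fix a smooth radial $\chi:\R^3\to[0,1]$ that equals $1$ on $\{|x|\le1\}$ and $0$ on $\{|x|\ge2\}$. Put $\chi_r=\chi(\cdot/r)$ and
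\[
\theta:=-\Delta\frac{1-\chi_r}{4\pi|x|},\qquad\xi:=-\nabla\frac{\chi_r}{4\pi|x|}*z,\qquad\omega_r:=\chi_r\omega,\qquad\Omega:=\omega_r*z .
\]
The function $\theta$ is a fixed smooth function of compact support and integral one, dilated to scale $r$. We have
\begin{equation}\label{eq:theta}
z=\theta*z+\dv\xi,\qquad(\Delta+R)\omega_r=-R+g\theta,\qquad\int\frac{\hat\theta}{\ke}\,\d k=0 .
\end{equation}
The last identity holds because $(1-\chi_r)/|x|$ vanishes at the origin. The second implies that $|\hat\omega_r|\le C(r^2\wedge|k|^{-2})$ and that
\begin{equation}\label{eq:AOmega}
\cA\Omega=-R*Z+g(1+\theta*z)-\omega_r*S .
\end{equation}
Lemma~\ref{lem:bdg}, \eqref{eq:symb} and $\int\omega_r^2\le Cr$ give
\begin{equation}\label{eq:sizes}
\begin{gathered}
\norm{\kappa*z}_p\le C\e,\qquad\norm S_p\le C\delta,\qquad\norm{\theta*z}_p+r\norm{\nabla\theta*z}_p\le Cr^{-1/2},\\
\norm\xi_p+\norm{\Gamma(\Omega)^{1/2}}_p\le Cr^{1/2},\qquad\norm\Omega_p+\delta^{-1}\norm{\omega_r*S}_p\le Cr^{3/2}.
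\end{gathered}
\end{equation}
By the first identity in \eqref{eq:theta}, every stationary field $F$ satisfies
\begin{equation}\label{eq:pair}
|\Ex[zF]|+\delta^{-1}|\Ex[SF]|\le C\big(r^{-1/2}\norm F_2+r^{1/2}\norm{\nabla F}_2\big).
\end{equation}
So $z$, although of order one, counts as $\tO(\e)$ when paired with a field that varies on scale $\ell$.

Let $K:=\kappa*\theta$ and $\psi(y):=1+\frac12\sin2y$. Define
\[
y:=-K*\tilde z,\qquad a:=\delta(\theta-K)*\tilde z,\qquad\lambda(t):=\Ex[Z\psi(y)],\qquad Y:=\frac{\rho\,\psi(y)}{\lambda}.
\]
Then $n=ZY$ has mean $\rho$. Lemma~\ref{lem:bdg} and \eqref{eq:rosen} give
\begin{equation}\label{eq:ysizes}
\norm y_m+\ell\norm{\Gamma(y)^{1/2}}_m\le C\e,\qquad\norm a_m+r\norm{\nabla a}_m\le C\delta r^{-1/2}.
\end{equation}
Since $\psi(y)=1+y+O(|y|^3)$, we have $\lambda=1+\Ex[zy]+\tO(\e^3)=1+\tO(\e^2)$. Consequently
\begin{equation}\label{eq:Ysizes}
\rho/3\le Y\le2\rho,\qquad\norm{Y-\rho}_m+\ell\norm{\Gamma(Y)^{1/2}}_m\le C\rho\e .
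\end{equation}

By \eqref{eq:ric}, $\cA y=a-(KR)*\sigma$. Here $KR$ is a pointwise product, and $|K|\le Cr^{-3}=\tO(\delta\e^2)$. Hence $\cA\psi(y)=a+\tO(\delta\e^2)$ in $L^m$. Now \eqref{eq:ito} and \eqref{eq:pair} give $\lambda'=\tO(\delta\e^2)$. Differentiating each term with \eqref{eq:mal}, we obtain
\begin{equation}\label{eq:AY}
\cA Y=\rho a+\mathfrak e,\qquad\norm{\mathfrak e}_m=\tO(\rho\delta\e^2),\qquad\mal{\mathfrak e}_m=\tO(\rho\delta\e).
\end{equation}

\begin{lemma}\label{lem:res}
$(Z,S,Y)$ is a trial triple, and $j,j'$ can be chosen so that
\[
\Ex[|j|^2/n]=o(\rho\delta\e^2),\qquad\Ex[|j'|^2/n]=\tO(1).
\]
\end{lemma}
\begin{proof}
Put $f=\rho a-\delta(Y-\rho)$. By \eqref{eq:AY} and \eqref{eq:theta},
\[
\res=\rho(a-S)+\dv(f\xi)+\res_1,\qquad
\res_1:=f\,\theta*z-\xi\cdot\nabla f+\delta(Y-\rho)\,\kappa*z+Z\mathfrak e .
\]
The first two terms have zero spatial average, so $\bar\res=\bar{\res_1}$ and $\Ex\res_1=0$. We have
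\[
\norm f_m+\ell\norm{\nabla f}_m=\tO(\rho\delta\e),\qquad\mal f_m+\ell\mal{\nabla f}_m=\tO(\rho\delta),\qquad\mal\xi_q\le Cr .
\]
With \eqref{eq:sizes}, these give $\norm{\res_1}_q=\tO(\rho\delta\e^2)$ and $\mal{\res_1}_q=\tO(\rho\delta\e)$. Take
\[
j:=\rho\nabla\Delta^{-1}(a-S)+f\xi+\nabla\Delta^{-1}\res_1 .
\]
By Lemma~\ref{lem:div}, the last two terms are $\tO(\rho\delta\ell\e^2)$ in $L^q$. For the first,
\[
\nabla\Delta^{-1}(a-S)=\delta\,\nabla\Delta^{-1}(\theta-K)*(\tilde z-z)-\delta(\xi-\kappa*\xi).
\]
By \eqref{eq:symb}, $\int(1-\hat\kappa)^2|k|^{-2}\bo^{-1}\d k\le C\ell$. So the right side has $L^p$ norm at most
\[
C\delta\big(\ell^{1/2}\sup\norm{\sigma-Z}_p+r^{1/2}\big)=o(\delta\ell\e).
\]
By \eqref{eq:Zmom} and H\"older's inequality, $\Ex[|j|^2/n]\le C\rho^{-1}\norm j_q^2=o(\rho\delta\e^2)$.

Similarly $\norm n_q+\mal n_q=\tO(\rho)$, so $j':=\nabla\Delta^{-1}n$ is $\tO(\rho\ell)$ in $L^q$. The conditions on $\bar\res$ and $\bar n$ follow from the first bound in Lemma~\ref{lem:div}.
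\end{proof}

\begin{lemma}\label{lem:energy}
Let $J:=Y\Omega$ and $I(t):=g\,\Ex[Y^2Z(1+\theta*z)]$. Then
\begin{gather}
\Ex[ZJ]=o(\e^2),\qquad\Ex[nJ]=o(\rho\e^2),\qquad\Ex[nY\,\omega_r*S]=o(\rho\delta\e^2),\label{eq:small}\\
\int_0^t\big(\Ex[n\,R*n]-I\big)\d s=o(\rho\delta\e^2)\,(t+\ell^2).\label{eq:BG}
\end{gather}
Further, for $\ell^2\le t\le T$,
\begin{equation}\label{eq:energy}
\Big|\frac1t\int_0^t\cL\,\d s-\tfrac12g\rho^2+c_0\delta^{5/2}\Big|\le C\delta^{5/2}(\delta t)^{-1/2}+o(\delta^{5/2}).
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1: small terms.}
By It\^o's isometry, the spectral density of $z(t)$ is
\[
\mathsf s(k)=\int_0^te^{-2(t-u)\bo(k)}\,g_u(k)\,\d u,\qquad g_u(k):=\int R(x)\,\Ex[Z(u,0)Z(u,x)]\cos(k\cdot x)\,\d x .
\]
Thus $\mathsf s\le C/\ke$. As $\int|\hat\omega_r|\ke^{-1}\d k\le Cr$, we get
\[
|\Ex[z\Omega]|\le Cr,\qquad|\Ex[z\,\omega_r*S]|+|\Ex[S\Omega]|\le C\delta r=C\eta\e^2 .
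\]
These bounds give \eqref{eq:small} with $Y$ replaced by $\rho$. By \eqref{eq:sizes} and \eqref{eq:Ysizes}, the error of this replacement satisfies the same bounds with $\e r^{3/2}\le r$ in place of $r$. This proves \eqref{eq:small}. It also shows that $\Ex[SY^2\Omega]=o(\rho\delta\e^2)$.

\medskip\noindent\textbf{Step 2: replacing $R$ by $g\theta$.}
By \eqref{eq:ito} and \eqref{eq:AOmega},
\[
\tfrac\d{\d t}\Ex[nJ]=I-\Ex[Y^2Z\,R*Z]-\Ex[nY\omega_r*S]-\Ex[SY^2\Omega]+\Ex[Z\Omega\,\cA(Y^2)]+\Ex[Z\,\Gamma(Y^2,\Omega)].
\]
The last two terms are bounded by $C\rho^2\delta r$ and $C\rho^2\e\ell^{-1}r^{1/2}$, and both are $o(\rho\delta\e^2)$. The gradient bound in \eqref{eq:Ysizes} gives
\begin{equation}\label{eq:comm}
\Ex\big[Z\,|R*n-Y\,R*Z|\big]\le C\rho\e/\ell=C\rho\e^3 .
\end{equation}
Integrating in time proves \eqref{eq:BG}.

\medskip\noindent\textbf{Step 3: expansion to second order.}
Expand $\psi(y)^2/\lambda^2$. By \eqref{eq:pair}, the cubic terms $\Ex[zy^2]$ and $\Ex[zy\,\theta*z]$ are $\tO(\e^3)$. The term $2\Ex[zy]$ cancels against $\lambda^{-2}$. Therefore
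\[
I=g\rho^2\big(1+\Ex[y^2]+2\Ex[y\,\theta*z]+\Ex[z\,\theta*z]+\tO(\e^3)\big),\qquad
\Ex[YS]=\rho\Ex[yS]+\tO(\rho\delta\e^3).
\]
By \eqref{eq:sigma}, Lemma~\ref{lem:bdg} and \eqref{eq:pair}, replacing $y$ by $-K*z$ changes these by $o(\delta^{5/2})$. Hence
\[
\tfrac12I-\Ex[YS]=\tfrac12g\rho^2+\tfrac12\rho\delta\int H\,\mathsf s\,\d k+o(\delta^{5/2}),\qquad
H:=(\hat\kappa^2-2\hat\kappa)\hat\theta^2+2\hat\kappa(1-\hat\kappa)\hat\theta+\hat\theta .
\]
For $u\geq A$, \eqref{eq:sigma} shows that $|g_u(k)-g|$ is at most $C|k|^2$ plus a term that vanishes as $\rho\to0$. Since $|H|\le C|\hat\theta|$, we may replace $\mathsf s$ by $g(1-e^{-2t\bo})/(2\bo)$, again at cost $o(\delta^{5/2})$. The exponential contributes at most $C\delta^2\int e^{-2t\ke}\ke^{-1}\d k=C\delta^2t^{-1/2}$. By \eqref{eq:theta}, the rest equals
\[
\frac{\delta^2}4\int\Big(\frac H\bo-\frac{\hat\theta}\ke\Big)\d k .
\]
Rescale $k$ by $\ell$ and let $\eta\to0$. Then $\hat\theta\to1$ and $H\to1-\hat\kappa^2$. The integrand is dominated by $C(\hat\kappa/\bo+1/\ke-1/\bo)$, which is integrable. By \eqref{eq:ric}, the expression is therefore, up to $o(\delta^{5/2})$,
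\[
-\frac12\int\Big(\bo-\ke-\delta+\frac{\delta^2}{2\ke}\Big)\d k
=-\frac{2^{3/2}\delta^{5/2}}{4\pi^2}\int_0^\infty\Big(x^3\sqrt{x^2+2}-x^4-x^2+\frac12\Big)\d x .
\]
The last integral equals $8\sqrt2/15$, so this is $-c_0\delta^{5/2}$. Together with \eqref{eq:BG}, this proves \eqref{eq:energy}.
\end{proof}

\subsection{Lower bound}
We prove Theorem~\ref{thm:moment}(a). Take $T=M\ell^2$ and $v=\varphi*n$. Put $Z':=\exp(h^v+\delta t)$, and in this subsection let $w:=\log(Z'/Z)$. Thus
\[
\d Z'=\big(\tfrac12\Delta Z'+(\delta-R*n)Z'\big)\d t+Z'\d W .
\]
Since $Z'\le e^{\delta t}U$ and $Z\ge e^{-\delta t}U$, we have $w\le2M$. The Gibbs variational principle, the entropy bound and Jensen's inequality give
\begin{equation}\label{eq:lb}
G^-(T)\ge\rho\delta T-\rho\log\Ex Z'(T)-\frac12\int_0^T\Ex[n\,R*n]\,\d t .
\end{equation}
Write $\err$ for any quantity of the form $o(\e^2)+\tO(\rho^{p-2})$. It is $o(\e^2)$ if $p>\frac52$, and $\tO(\rho^{p-2})$ otherwise. Our goal is to show that
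\begin{equation}\label{eq:goal}
\Ex Z'(T)\le1+\rho^{-1}\Pi(T)+\err,\qquad\text{where }\ \Pi(t):=\int_0^t\big(\rho\delta-\Ex[n\,R*n]+\Ex[YS]\big)\d s .
\end{equation}

\medskip\noindent\textbf{Step 1: the damped test function.}
We have $J\ge-Y\int\omega_r\ge-C$, so $Q:=e^{w-J}\le C_M$. Apply \eqref{eq:ito} to $Z'$ and $Ye^{-J}$, and use \eqref{eq:AOmega}. The result is
\begin{equation}\label{eq:nQ}
\tfrac\d{\d t}\Ex[nQ]=\Ex[nQ(\Theta_1+\Theta_2)],
\end{equation}
where
\begin{align*}
\Theta_1&:=\delta+\cA Y/Y-gY(1+\theta*z)+Y\,\omega_r*S,\\
\Theta_2&:=(Y\,R*Z-R*n)-\Omega\,\cA Y-2\Gamma(Y,\Omega)-\Omega\,\Gamma(Y)/Y+\tfrac12\Gamma(J).
\end{align*}
Since $\Ex n$ is constant, $\Ex[Z\cA Y]=\Ex[YS]$. So \eqref{eq:small} and \eqref{eq:BG} give
\begin{equation}\label{eq:Theta1mean}
\int_0^t\Ex[n\Theta_1]\,\d s=\Pi(t)+o(\rho\e^2).
\end{equation}

\medskip\noindent\textbf{Step 2: bounding $\Theta_1$ and $J$.}
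Third moments of $Z$ may be unbounded, so we measure fields by
\[
\cN(X):=\Ex[Z\,\fm(X)]^{1/2},\qquad\fm(x):=x^2\wedge|x| .
\]
As $\sqrt\fm$ is subadditive, $\cN$ satisfies the triangle inequality. We claim that
\begin{equation}\label{eq:N}
\cN(\Theta_1/\delta)^2+\cN(J)^2=o(\e^2).
\end{equation}

For $s\ge1$, let $Z_s$ be the average of $Z$ over the ball $\{|x|\le s\}$, and let $X^*$ be the supremum of $|X|$ over this ball. Lemma~\ref{lem:bdg} gives $\norm{Z_s-1}_p\le Cs^{-1/2}$. By stationarity, and since $\fm(x)\le x^2\wedge|x|^{p-1}$,
\begin{equation}\label{eq:ball}
\cN(X)^2\le\Ex[Z_s\,\fm(X^*)]\le\norm{X^*}_2^2+Cs^{-1/2}\norm{X^*}_p^{p-1}.
\end{equation}
We bound such suprema by the Sobolev inequality, applying Lemma~\ref{lem:bdg} to derivatives. For $X=\theta*(\tilde z-z)$ and $s=r$, we get $\norm{X^*}_p\le Cr^{-1/2}\sup\norm{\sigma-Z}_p$. Hence $\cN(X)^2=o(\e^2)$.

Next, decompose $\omega_r=\sum_s\omega^s$ over dyadic $s\in[1,r/2]$, with $\omega^s$ supported in $\{|x|\le Cs\}$ and $|\nabla^i\omega^s|\le C_is^{-1-i}$. Let $u$ be $z$ or $z-\kappa*z$, and let $X=\delta\,\omega^s*u$. Then $\norm{X^*}_p\le C\delta s^{3/2}$, and \eqref{eq:ball} gives
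\[
\cN(X)^2\le C\delta^2s^3+C\delta^{p-1}s^{3p/2-2}.
\]
Summing the square roots over $s$ yields $\cN(\delta\,\omega_r*u)^2\le C\eta^3\e^2+C\e^p=o(\e^2)$. This controls $J$ and $Y\omega_r*S/\delta$.

Finally, $a-\delta y=\delta\,\theta*\tilde z$. So, by \eqref{eq:AY},
\[
\Theta_1/\delta=\theta*(\tilde z-z)+Y\omega_r*S/\delta+X',\qquad\norm{X'}_q=\tO(\e^2).
\]
Since $\cN(X')^2\le\norm Z_q\norm{X'}_q^{q-1}=o(\e^2)$, the claim \eqref{eq:N} follows.

\medskip\noindent\textbf{Step 3: bounding $\Theta_2$.}
We claim that
\begin{equation}\label{eq:Theta2}
\Ex[Ze^{-J}|\Theta_2|]=\delta\cdot\err .
\end{equation}
Recall that $e^{-J}\le C$. By \eqref{eq:comm}, \eqref{eq:sizes} and \eqref{eq:ysizes}--\eqref{eq:AY}, the first four terms of $\Theta_2$ contribute at most
\[
C\rho\big(\e^3+\delta r+\e\ell^{-1}r^{1/2}+\delta\e^2r^{3/2}\big)=o(\delta\e^2).
\]
For the last term, $\Gamma(J)\le C\rho^2\Gamma(\Omega)+CJ^2\Gamma(y)$. As $e^{-J}J^2\le C|J|$, the second summand contributes $\tO(\delta\e^3)$.

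It remains to treat $\Gamma(\Omega)$, which we do scale by scale. Let $\Gamma_s^*$ be the supremum of $\Gamma(\omega^s*z)$ over $\{|x|\le s\}$. The bracket part of $\Gamma_s^*$ is at most $Cs^{-2}\int_{|x|\le Cs}Z^2$, and the gradient part is bounded as in Step~2. This gives $\norm{\Gamma_s^*}_{p/2}\le Cs$. Moreover $\omega_r\geq0$, and $\omega_r\ge c/s$ on $\{|x|\le2s\}$. So $J\ge c\rho s^2Z_s-C$ on $\{|x|\le s\}$. We also have
\[
Z_se^{-c\rho s^2Z_s}\le1+\min\Big(|Z_s-1|,\frac C{\rho s^2}\Big)\le1+C(\rho s^2)^{p-3}|Z_s-1|^{p-2}.
\]
By stationarity and H\"older's inequality,
\[
\Ex[Ze^{-J}\Gamma(\omega^s*z)]\le C\,\Ex\big[Z_se^{-c\rho s^2Z_s}\Gamma_s^*\big]\le Cs+C\rho^{p-3}s^{(3p-8)/2}.
\]
The map $F\mapsto\Gamma(F)^{1/2}$ is subadditive, and $p<\frac83$. Summing square roots over $s$, we obtain
\begin{equation}\label{eq:screen}
\rho^2\,\Ex[Ze^{-J}\Gamma(\Omega)]\le C\rho^2(r+\rho^{p-3})\le C\delta\,(\eta\e^2+\rho^{p-2}).
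\end{equation}
This proves \eqref{eq:Theta2}.

\medskip\noindent\textbf{Step 4: a Gronwall argument.}
Let $\cE(t):=\Ex[n(Q-1-\log Q)]\ge0$. Since $Q\le C_M$,
\[
(Q-1)^2\le C_M(Q-1-\log Q),\qquad|Q-1||x|\le(Q-1)^2+C_M\fm(x).
\]
Write $Q\Theta_1=\Theta_1+(Q-1)\Theta_1$ in \eqref{eq:nQ}. Then \eqref{eq:Theta1mean}, \eqref{eq:N} and \eqref{eq:Theta2} give
\begin{equation}\label{eq:nQbd}
\Ex[nQ](t)\le\rho+\Pi(t)+C_M\delta\int_0^t\cE\,\d s+\rho\cdot\err .
\end{equation}
Next use \eqref{eq:key}, with $\rho\delta$ added to the right side to account for the shift by $\delta t$. The term $\Ex[\bar\res\,\bar w]$ is $o_L(1)$, by $w\le2M$ and the analog of \eqref{eq:mean}. Also $\frac12n|\nabla w|^2-j\cdot\nabla w\ge-|j|^2/(2n)$. So Lemma~\ref{lem:res} gives
\[
\Ex[nw](t)\ge\Pi(t)-o(\rho\e^2).
\]
Now $\cE=\Ex[nQ]-\rho-\Ex[nw]+\Ex[nJ]$, and the two occurrences of $\Pi$ cancel. By \eqref{eq:small} and Gronwall's inequality, $\cE=\rho\cdot\err$ on $[0,T]$. Hence, at time $T$,
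\[
\Ex[Z(Q-1)^2]=\err,\qquad\Ex[nQ]\le\rho+\Pi(T)+\rho\cdot\err .
\]

To return to $Z'=Ze^w$, note that $|e^w-1|\le|Q-1|+C_M(|J|\wedge1)$. Thus
\[
e^w-Q\le e^wJ\le J+C_M\big((Q-1)^2+\fm(J)\big).
\]
Since $\Ex n=\rho$ and $\Ex Z=1$, we also have
\[
\Ex[ZQ]=\rho^{-1}\Ex[nQ]-\Ex[Z(Q-1)(Y/\rho-1)].
\]
The last expectation is at most $C\e\sqrt{\err}$ in absolute value, which is again of the form $\err$. With \eqref{eq:small} and \eqref{eq:N}, these bounds prove \eqref{eq:goal}.

\medskip\noindent\textbf{Step 5: conclusion.}
By \eqref{eq:lb} and \eqref{eq:goal}, $G^-(T)\ge\int_0^T\cL\,\d t-\rho\cdot\err$. Lemmas~\ref{lem:finite} and~\ref{lem:energy} now give
\[
\Lambda^-(\rho)\ge\tfrac12g\rho^2-\big(c_0+CM^{-1/2}+o(1)\big)\delta^{5/2}-\tO(\rho^p).
\]
If $p>\frac52$, send $\rho\to0$, $\eta\to0$ and $M\to\infty$, in this order. If $p_*\le\frac52$, fix $\eta$ and $M$, and choose $p\in(s\vee2,p_*)$. This proves Theorem~\ref{thm:moment}(a).

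\subsection{Upper bound}
Take $T=\rho^{-3}$. Then $\delta T\to\infty$ and $\tO(1)=o(T\delta^{5/2})$. Combining Proposition~\ref{prop:dual} with Lemmas~\ref{lem:finite}, \ref{lem:res} and~\ref{lem:energy}, we obtain
\begin{equation}\label{eq:ub}
\Lambda_L(\rho)+\frac\cD T\le\tfrac12g\rho^2-c_0\delta^{5/2}+o(\delta^{5/2}).
\end{equation}
Since $\cD\ge0$, this proves Theorem~\ref{thm:moment}(b).

\subsection{Necessity of the moment condition}\label{sect:nec}
We prove Theorem~\ref{thm:moment}(c). Here $\rho$ is fixed and $T$ is arbitrary. Apply Proposition~\ref{prop:dual} to the triple $(U,0,\rho)$, where $U$ is now driven by $B^*$. We have $j=0$ and $\cL\le\frac12g\rho^2+o_L(1)$. The first bound of Lemma~\ref{lem:bdg}, with $\ke$ in place of $\bo$, gives $\norm{\bar U-1}_2=o_L(1)$ and $\norm{j'}_p^2\le C\rho^2T^{1/2}$. Therefore
\begin{equation}\label{eq:crude}
\Lambda_L(\rho)+\cD/T\le\tfrac12g\rho^2+CT^{-1/2}+o_L(1).
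\end{equation}
We show that each peak of height $1/\rho$ contributes a fixed amount to $\cD$.

\medskip\noindent\textbf{Step 1: the cost of a peak.}
For $i\in\Z^3$, let $\fa_i(t)$ be the integral of $U(t)$ over $i+[0,1]^3$, and let $\fa:=\fa_0$. For a constant $K_0$ chosen in Step~2, define the event
\[
E_t:=\Big\{\fa(t)>1/\rho,\ \ \int_{\R^3}e^{-2|x|}U(t,x)\,\d x<K_0\,\fa(t)\Big\}.
\]
Let $\mathsf B=[t+1,t+2]\times\{|x|\le20\}$ and
\[
d:=\iint_{\mathsf B}\big((v-\rho\,\varphi*U)^2+\rho\,U|\nabla w|^2\big).
\]
We claim that $\Ex^*d\ge c\,\Pr^*[E_t]$.

Let $\vartheta$ be a nonnegative smooth bump in the unit ball minus its translate by $(10,0,0)$. Let $\alpha$ be a fixed smooth bump, translated to $(t+1,t+2)$, and put $f=\alpha'\vartheta+\frac12\alpha\Delta\vartheta$. By \eqref{eq:she},
\[
X:=-\iint f\,R*U=\iint\alpha\,(R*\vartheta)\,U\,\d W^*\,\d x .
\]
Test \eqref{eq:w} against $f$. At each time $\partial_tf+\frac12\Delta f$ has integral zero, so it is the divergence of a smooth field supported in $\{|x|\le20\}$. Also $\varphi*v=\rho R*U+\varphi*(v-\rho\varphi*U)$. Hence
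\begin{equation}\label{eq:local}
\rho|X|\le C\sqrt d+C\iint_{\mathsf B}\big((1+|\nabla\log U|)|\nabla w|+|\nabla w|^2\big).
\end{equation}

Condition on $B^*$ up to time $t$, and assume $E_t$. Write $U=\int\cG(\cdot\,;t,x')U(t,x')\,\d x'$ on $\mathsf B$. Consider the suprema over $\mathsf B$ of $\cG/\hk$, of its reciprocal, and of the norm of its gradient. By the Feynman--Kac formula and Kolmogorov's criterion, their moments grow at most polynomially in $|x'|$, uniformly in $L$. So $\sup_{\mathsf B}|\nabla U|/\fa(t)$ has bounded conditional expectation. By Jensen's inequality, so does $\sup_{\mathsf B}\fa(t)/U$. Likewise, the conditional fourth moment of $X$ is at most $C\fa(t)^4$.

The positive and negative parts of $R*\vartheta$ have supports at distance greater than $2$. So It\^o's isometry bounds the conditional second moment of $X$ from below by $c\,\fa(t)^2$. By the Paley--Zygmund and Markov inequalities, with conditional probability at least $c$ we have
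\[
|X|\ge c\,\fa(t),\qquad\inf_{\mathsf B}U\ge c\,\fa(t),\qquad\sup_{\mathsf B}|\nabla\log U|\le C .
\]
Since $\rho\,\fa(t)>1$, on this event \eqref{eq:local} gives $c\le C(\sqrt d+d)$. This proves the claim. It holds equally for all spatial translates of $\mathsf B$, so $\cD\ge c\int_0^{T-3}\Pr^*[E_t]\,\d t$.

\medskip\noindent\textbf{Step 2: from peaks to moments.}
On $\R^3$, the field $U(t,\cdot)$ has the law of the solution at time $0$ started from $1$ at time $-t$. The latter is an $L^2$-bounded martingale in $t$. Call its limit $U(\infty,\cdot)$, and from now on write $\fa_i=\fa_i(\infty)$. The event $E_t$ is an open condition on two linear functionals of $U(t)$. Letting $L\to\infty$ and then $T\to\infty$ in \eqref{eq:crude}, we therefore get
\[
c\,\Pr[E_\infty]\le\tfrac12g\rho^2-\Lambda^+(\rho).
\]
Under the hypothesis of (c), it follows that $\Pr[E_\infty]\le C\rho^s$ for all small $\rho$.

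Almost surely some $i$ maximizes $\fa_ie^{-|i|}$. For this $i$ we have $\fa_i\ge e^{|i|}\fa_0$, and $\fa_{i'}\le e^{|i'-i|}\fa_i$ for every $i'$. So the second condition in $E_\infty$ holds at $i$, if $K_0$ is a large enough absolute constant. By stationarity, for large $u$,
\[
\Pr[\fa_0>u]\le C\sum_{i\in\Z^3}\big(ue^{|i|}\big)^{-s}\le Cu^{-s}.
\]
Thus $\sup_t\norm{\fa(t)}_{s'}\le\norm{\fa_0}_{s'}<\infty$ for $1\le s'<s$. Evolving for one more unit of time gives
\[
\norm{U(t+1,0)}_{s'}\le C\norm{(\hk_1*U(t))(0)}_{s'}\le C\norm{\fa(t)}_{s'} .
\]
Hence $p_*\ge s$. This completes the proof of Theorem~\ref{thm:moment}.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:field}}\label{sect:final}

\begin{lemma}\label{lem:legendre}
The limit \eqref{eq:Phi} exists, and $\Phi_L(\zeta)=\sup_{\rho>0}\,(\rho\zeta-\Lambda_L(\rho))$.
\end{lemma}
\begin{proof}
For $\zeta\in\R$ let $\Phi_{L,t}(\zeta):=-(tL^3)^{-1}\log\Pr[h(t,0)\le-\zeta t]$. This function is nonnegative and nondecreasing. It is convex by Pr\'ekopa's theorem, since $h(t,0)$ is convex in the noise. Also $\Pr[h(t,0)\le1]\ge1-e^{-1}$, and adding a constant drift to $B$ shifts $h$ by a multiple of $t$. By the Cameron--Martin formula, $\Phi_{L,t}(\zeta)\le C(1+\zeta^2)$ for $t\ge1$.

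Every sequence $t\to\infty$ thus has a subsequence along which $\Phi_{L,t}$ converges locally uniformly to a finite, convex, nondecreasing function $\Psi$. Apply Laplace's method to
\[
\Ex e^{-Nh(t,0)}=Nt\int_\R e^{tL^3(\rho\zeta-\Phi_{L,t}(\zeta))}\,\d\zeta,
\]
using Chebyshev's inequality at $2\rho$ to control large $\zeta$. This gives $\Lambda_L(\rho)=\sup_\zeta(\rho\zeta-\Psi(\zeta))$ for all $\rho>0$. Legendre inversion identifies $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Taking $\rho=\zeta/g$ in Lemma~\ref{lem:legendre} gives
\begin{equation}\label{eq:easy}
\Phi(\zeta)-\frac{\zeta^2}{2g}\ge\tfrac12g\rho^2-\Lambda^+(\rho).
\end{equation}
By Theorem~\ref{thm:moment}(b), the inequality $\ge$ holds in \eqref{eq:LHY}. By Theorem~\ref{thm:moment}(c), the left side of \eqref{eq:easy} can be $O(\zeta^s)$ only if $s\le p_*$.

For the reverse bounds, note that each $\Lambda_L$ is convex and that $\Lambda^\pm(\rho)=(\frac12+o(1))g\rho^2$. For small $\zeta$ and large $L$, the concave function $\rho\zeta-\Lambda_L(\rho)$ is larger at $\zeta/g$ than at $\zeta/(2g)$ and $2\zeta/g$. Its supremum is therefore attained between these two points. On this interval the convex functions $\Lambda_L$ are equicontinuous, so
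\[
\Phi(\zeta)\le\sup\big\{\rho\zeta-\Lambda^-(\rho):\ \zeta/(2g)\le\rho\le2\zeta/g\big\}.
\]
Insert Theorem~\ref{thm:moment}(a). If $p_*>\frac52$, only $\rho=(1+o(1))\zeta/g$ matters, and we obtain $\le$ in \eqref{eq:LHY}. If $p_*\le\frac52$, we obtain $\Phi(\zeta)\le\zeta^2/(2g)+O(\zeta^s)$ for every $s<p_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Construct $Z$ and $\tilde z$ from $B^*$. For $f\in C_c^\infty$ with $\int f=0$, put $f_\ell=\ell^{-3}f(\cdot/\ell)$. In $\int f_\ell h$ we replace $h$ by $\log Z$ and then by $\tilde z$, with errors $o(\e)$ in probability.

\medskip\noindent\textbf{Step 1: from $h$ to $\log Z$.}
By \eqref{eq:ub} and Theorem~\ref{thm:moment}(a), $\cD=o(T\delta^{5/2})$. Since $\Ex[1/n]\le C/\rho$, the Cauchy--Schwarz inequality gives
\[
\frac1T\int_0^{T-1}\av{|\nabla(h-\log Z)|}\,\d t=o(\e/\ell).
\]
The F\"ollmer drift is unique, so the joint law of $(h,Z)$ is translation invariant. Write $f$ as the divergence of a compactly supported field. Then $\int f_\ell\,(h-\log Z)=o(\e)$ in $L^1$ at each of the random times $t_0+\ell^2\tau_i$.

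\medskip\noindent\textbf{Step 2: from $\log Z$ to $\tilde z$.}
As in \cite{DGRZ}, we use the Clark--Ocone formula. Let $\mathcal F_s$ be the filtration of $B^*$. By \eqref{eq:DZ},
\[
\int f_\ell\log Z(t)=\int_0^t\!\!\int F_s\,Z\,\d W^*\,\d x',\qquad
F_s(x'):=\int f_\ell(x)\,\Ex\Big[\frac{\cG^Z(t,x;s,x')}{Z(t,x)}\,\Big|\,\mathcal F_s\Big]\d x .
\]
The variable $\int f_\ell z(t)$ has the same form, with $P_{t-s}*f_\ell$ in place of $F_s$. By It\^o's isometry and H\"older's inequality, it suffices to prove that
\begin{equation}\label{eq:CO}
\int_0^t\!\!\int\norm{F_s-P_{t-s}*f_\ell}_m^2\,\d x'\,\d s=o(\e^2).
\end{equation}
The kernel $\cG^Z(t,\cdot\,;s,\cdot)$ is independent of $\mathcal F_s$. So \eqref{eq:Zmom} and the conditional Cauchy--Schwarz inequality give $\norm{F_s}_m\le CP_{t-s}*|f_\ell|$. The times $s>t-A$ therefore contribute $\tO(\ell^{-3})$ to \eqref{eq:CO}.

For $s\le t-A$, replace $1/Z$ by $1/Z_A$. Their difference tends to zero in every $L^m$, by \eqref{eq:Zmom} and \eqref{eq:sigma}. So the replacement costs $o(1)\int_0^t\norm{P_s*|f_\ell|}_{L^2}^2\d s=o(\e^2)$. After it, $F_s$ becomes $\mu*P_{t-A-s}*f_\ell$, where
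\[
\mu(x-x''):=\Ex\big[\cG^Z(t,x;t-A,x'')/Z_A(t,x)\big]
\]
is an even probability density bounded by $CP_A$. Both $\mu$ and $P_A$ give vanishing mass to $\{|x|>A\}$. By dominated convergence, $\int|\hat f(\ell k)|^2|\hat\mu-\hat P_A|^2\bo^{-1}\d k=o(\e^2)$. This proves \eqref{eq:CO}. Finally, \eqref{eq:sigma} and Lemma~\ref{lem:bdg} allow us to replace $z$ by $\tilde z$.

\medskip\noindent\textbf{Step 3: the Gaussian limit.}
Put $t_i=t_0+\ell^2\tau_i$ and $F_i(s)=\mathbf1_{\{s\le t_i\}}P_{t_i-s}*(f_i)_\ell$. Given $t_0$, the variables $\e^{-1}\int(f_i)_\ell\,\tilde z(t_i)$ are the terminal values of continuous martingales. Their brackets are
\[
\e^{-2}\int\d s\iint R(x-x')\,F_i(s,x)F_j(s,x')\,\sigma(s,x)\sigma(s,x')\,\d x\,\d x' .
\]
The field $\sigma$ is bounded by $A$ and has range of dependence $CA$. Also $|F_i|\le C\ell^{-3}$ and $\iint F_i^2\le C\e^2$. So the variances of the brackets tend to zero. By \eqref{eq:sigma}, $\int R(x)\Ex[\sigma(s,0)\sigma(s,x)]\,\d x\to g$ uniformly in $s\ge A$. Since $t_0/\ell^2\to\infty$ in probability and $\bo(k/\ell)=\delta\,\bo_1(k)$, the means of the brackets converge to \eqref{eq:cov}. The martingale central limit theorem completes the proof.
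\end{proof}

\begin{thebibliography}{BBCOS26}
\bibitem[BG20]{BG} N.~Barashkov and M.~Gubinelli. A variational method for $\Phi^4_3$. \emph{Duke Math. J.} 169, 2020.
\bibitem[BBCOS26]{BBCOS} G.~Basti, M.~Brooks, S.~Cenatiempo, A.~Olgiati and B.~Schlein. The Lee--Huang--Yang energy for a dilute gas of hard spheres: an upper bound. arXiv:2603.13084.
\bibitem[BA09]{BA} I.~Ben-Ari. Large deviations for partition functions of directed polymers in an IID field. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45, 2009.
\bibitem[Bis73]{Bismut} J.-M.~Bismut. Conjugate convex functions in optimal stochastic control. \emph{J. Math. Anal. Appl.} 44, 1973.
\bibitem[Bog47]{Bog} N.~N.~Bogoliubov. On the theory of superfluidity. \emph{J. Phys. (USSR)} 11, 1947.
\bibitem[BD98]{BoueDupuis} M.~Bou\'e and P.~Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} 26, 1998.
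\bibitem[BD00]{BD} \'E.~Brunet and B.~Derrida. Probability distribution of the free energy of a directed polymer in a random medium. \emph{Phys. Rev. E} 61, 2000.
\bibitem[CC22]{CC} M.~Cafasso and T.~Claeys. A Riemann--Hilbert approach to the lower tail of the Kardar--Parisi--Zhang equation. \emph{Comm. Pure Appl. Math.} 75, 2022.
\bibitem[CH02]{CH} P.~Carmona and Y.~Hu. On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Related Fields} 124, 2002.
\bibitem[CCM19]{CCM} F.~Comets, C.~Cosco and C.~Mukherjee. Renormalizing the Kardar--Parisi--Zhang equation in $d\ge3$ in weak disorder. arXiv:1902.04104.
\bibitem[CG20]{CG} I.~Corwin and P.~Ghosal. Lower tail of the KPZ equation. \emph{Duke Math. J.} 169, 2020.
\bibitem[CNN20]{CNN} C.~Cosco, S.~Nakajima and M.~Nakashima. Law of large numbers and fluctuations in the sub-critical and $L^2$ regions for SHE and KPZ equation in dimension $d\ge3$. arXiv:2005.12689.
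\bibitem[CGM10]{CGM} M.~Cranston, D.~Gauthier and T.~Mountford. On large deviations for the parabolic Anderson model. \emph{Probab. Theory Related Fields} 147, 2010.
\bibitem[DL98]{DL} B.~Derrida and J.~L.~Lebowitz. Exact large deviation function in the asymmetric exclusion process. \emph{Phys. Rev. Lett.} 80, 1998.
\bibitem[DGRZ18]{DGRZ} A.~Dunlap, Y.~Gu, L.~Ryzhik and O.~Zeitouni. Fluctuations of the solutions to the KPZ equation in dimensions three and higher. arXiv:1812.05768.
\bibitem[EK01]{EK} T.~Emig and M.~Kardar. Probability distributions of line lattices in random media from the 1D Bose gas. \emph{Nuclear Phys. B} 604, 2001.
\bibitem[F\"ol85]{Follmer} H.~F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer, 1985.
\bibitem[FS20]{FS1} S.~Fournais and J.~P.~Solovej. The energy of dilute Bose gases. \emph{Ann. of Math.} 192, 2020.
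\bibitem[FS23]{FS2} S.~Fournais and J.~P.~Solovej. The energy of dilute Bose gases II: the general case. \emph{Invent. Math.} 232, 2023.
\bibitem[Jas55]{Jastrow} R.~Jastrow. Many-body problem with strong forces. \emph{Phys. Rev.} 98, 1955.
\bibitem[JL24]{JL} S.~Junk and H.~Lacoin. The tail distribution of the partition function for directed polymer in the weak disorder phase. arXiv:2405.04335.
\bibitem[Kar87]{Kardar} M.~Kardar. Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities. \emph{Nuclear Phys. B} 290, 1987.
\bibitem[KPZ86]{KPZ} M.~Kardar, G.~Parisi and Y.-C.~Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem[LD26]{LD} P.~Le~Doussal. Weak noise large deviations of the 2d stochastic heat equation. arXiv:2612.36338.
\bibitem[LHY57]{LHY} T.~D.~Lee, K.~Huang and C.~N.~Yang. Eigenvalues and eigenfunctions of a Bose system of hard spheres and its low-temperature properties. \emph{Phys. Rev.} 106, 1957.
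\bibitem[Leh13]{Lehec} J.~Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49, 2013.
\bibitem[MU17]{MU} J.~Magnen and J.~Unterberger. The scaling limit of the KPZ equation in space dimension 3 and higher. arXiv:1702.03122.
\bibitem[MSV18]{MSV} B.~Meerson, P.~V.~Sasorov and A.~Vilenkin. Nonequilibrium steady state of a weakly-driven Kardar--Parisi--Zhang equation. \emph{J. Stat. Mech.}, 2018.
\bibitem[NN20]{NN} Y.~Nakayama and Y.~Nishida. Efimov effect at the Kardar--Parisi--Zhang roughening transition. arXiv:2010.15161.
\bibitem[SMP17]{SMP} P.~Sasorov, B.~Meerson and S.~Prolhac. Large deviations of surface height in the $1+1$-dimensional Kardar--Parisi--Zhang equation: exact long-time results for $\lambda H<0$. \emph{J. Stat. Mech.}, 2017.
\bibitem[Tsa22]{Tsai} L.-C.~Tsai. Exact lower tail large deviations of the KPZ equation. \emph{Duke Math. J.} 171, 2022.
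\bibitem[YY09]{YY} H.-T.~Yau and J.~Yin. The second order upper bound for the ground energy of a Bose gas. \emph{J. Stat. Phys.} 136, 2009.
\end{thebibliography}
\end{document}
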